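\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\def\Z{\mathbb Z}\def\T{\mathbb T}\def\R{\mathbb R}\def\LL{\mathbb L}
\def\cK{\mathcal K}\def\cA{\mathcal A}\def\cN{\mathcal N}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\eps{\epsilon}
\def\la{\langle}\def\ra{\rangle}

\title[The weak quasi-ergodic hypothesis]{The weak quasi-ergodic hypothesis for typical nearly integrable Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We add a Gaussian random $C^\infty$ potential to a nearly integrable positive definite Hamiltonian with $n\ge3$ degrees of freedom. With probability tending to one as the perturbation tends to zero, a single orbit has a closure of almost full measure in the energy surface. This closure contains a family of KAM tori of almost full measure, any two of which are joined by a heteroclinic orbit.
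\end{abstract}
\maketitle

\section{Introduction}
Arnold's example \cite{A64} led him to conjecture \cite{A66} that a general nearly integrable system with $n\ge3$ degrees of freedom is unstable: given neighborhoods of two unperturbed tori of the same energy, some orbit meets both once the perturbation is small enough. Here the size of the perturbation depends on the neighborhoods. So the statement does not tell whether, in one fixed system, a KAM torus can be reached or left. That question belongs to an older conjecture of Ehrenfest and Birkhoff.

\smallskip
\noindent{\bf Quasi-ergodic hypothesis.} {\it On a typical energy surface of a typical Hamiltonian system, some orbit is dense.}
\smallskip

We prove it up to a set of small measure for the systems
\begin{equation}\label{H}
H(p,q)=h(p)+\eps\big(P(p,q)+V(q)\big),\qquad (p,q)\in B\times\T^n,\quad \T^n=\R^n/\Z^n .
\end{equation}
Here $B\subset\R^n$ is a closed ball, $h$ and $P$ are real analytic, and $\partial^2h$ is positive definite. We fix $E>\min h$ with $h>E$ on $\partial B$. No condition is imposed on $P$, which may vanish. The word ``typical'' refers to the potential $V$.

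\begin{defi}
Fix $\sigma>0$ and $\iota\in\{0,1\}$. Put $w(t)=t^{-\sigma-\iota\log\log(et)}$ for $t\ge1$ and $w(t)=1$ for $t<1$. The \emph{random potential} is
$$V(q)=\sum_{k\in\Z^n}w(|k|)\,\xi_k\,e^{2\pi i\la k,q\ra},$$
where the $\xi_k$ are standard complex Gaussian variables, independent except for the relations $\xi_{-k}=\bar\xi_k$.
\end{defi}

For $\iota=1$ the law of $V$ is a probability measure of full support on $C^\infty(\T^n)$. For $\iota=0$ it is the usual finitely differentiable field with a power spectrum. By a \emph{KAM torus} we mean an invariant $C^1$ Lagrangian graph on which the flow is conjugate to a Diophantine linear flow.

\begin{theo}\label{main}
Let $n\ge3$ and $\sigma\ge\sigma_0(n)$. For every $\delta>0$ there is $\eps_0>0$ such that, for each $\eps\in(0,\eps_0)$, the following holds with probability at least $1-\delta$. The surface $H^{-1}(E)$ contains a family $\mathfrak T$ of KAM tori, whose union is compact and has normalized Liouville measure at least $1-\delta$, such that
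\begin{enumerate}
\item for any $\cT,\cT'\in\mathfrak T$ there is an orbit with $\alpha$-limit set $\cT$ and $\omega$-limit set $\cT'$;
\item there is an orbit whose $\omega$-limit set contains every torus of $\mathfrak T$.
\end{enumerate}
\end{theo}

In particular, all these tori are Lyapunov unstable, and every continuous first integral is constant on their union. Arnold's statement holds for them with $\eps$ independent of the neighborhoods. We do not obtain an orbit which is dense in the whole surface, and we make no claim about Baire genericity or about analytic $V$.

To reach a KAM torus an orbit has to follow infinitely many resonances and to cross infinitely many strong double resonances. Qualitative genericity is then insufficient: the probability of failure at each scale must be estimated, and the estimates must be summable. We obtain such estimates from the action alone, without constructing any normally hyperbolic cylinder.

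Transition chains are defined in Section 2, where Theorem \ref{chain} on their existence is stated. Section 3 gives a normal form at each scale, and Section 4 selects the resonances. In Section 5 we prove that the averaged systems are non-degenerate with high probability. In Section 6 we compare their action with the true one and deduce two criteria for diffusion. Section 7 shows that these criteria suffice to cross a double resonance. Theorem \ref{chain} is proved in Section 8, and Theorem \ref{main} in Section 9. The appendices contain a generic property of Ma\~n\'e sets and the construction of connecting orbits.

Arnold diffusion along finitely many resonances is known for cusp-residual smooth perturbations of positive definite systems. See Cheng \cite{C17,C18}, Kaloshin and Zhang \cite{KZ} and Marco \cite{Mar} for $n=3$, and Bernard, Kaloshin and Zhang \cite{BKZ} and Cheng and Xue \cite{CX} for general $n$. Orbits accumulating on KAM tori were constructed for special perturbations in \cite{KZZ,KS,ZC}; see \cite{FPSS} for recent density results near integrable analytic tori and equilibria. The closest work is that of Guardia and Kaloshin \cite{GK}. With two and a half degrees of freedom and finite smoothness, they find a dense set of perturbations for which an orbit accumulates on all KAM tori of a Diophantine class. They point out that this set is not generic, and they expect the same conclusion after adding a potential with random Fourier coefficients. Theorem \ref{main} establishes a Gaussian version of this expectation, for most tori, in every dimension.

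Several ideas are borrowed. The zigzag of resonances converging to a Diophantine frequency comes from \cite{GK}. The variational mechanisms go back to Mather \cite{M93}, Cheng and Yan \cite{CY} and Bernard \cite{Be}. The cohomology equivalence for autonomous systems is due to Li and Cheng \cite{LC}, and its use near a double resonance to Cheng \cite{C17}. Our probability estimates are quantitative relatives of the dimension counts of \cite{CY} and of Bernard and Contreras \cite{BC}.

\section{Transition chains}
We always assume $\|V\|_{C^2}\le\eps^{-1/2}$, and we extend $H$ to a Tonelli Hamiltonian without changing $\{H\le E\}$. Let $L$ be its Lagrangian and $\alpha$ its Mather function. The set $\cK=\{c:\alpha(c)\le E\}$ is a convex body. We work on the covering $M=\R^n/2\Z^n$ of $\T^n$.

For a $1$-form $\mu$, in particular for a constant form $c$, put
$$A_\mu(\gamma)=\int\big(L(\gamma,\dot\gamma)+E-\mu(\dot\gamma)\big)dt .$$
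Among the parametrizations of a curve, the one with energy $E$ has the least action, and its speed is bounded above and below. We use it unless another one is specified.

For $c\in\partial\cK$ let $d_c(x,x')$ be the infimum of $A_c$ over the curves in $M$ from $x$ to $x'$. The infimum over curves of duration at least $T$ converges uniformly, as $T\to\infty$, to the Peierls barrier $B_c$. The Aubry set $\cA(c)=\{x:B_c(x,x)=0\}$ is divided into static classes by the relation $B_c(x,x')+B_c(x',x)=0$. A curve is semi-static if each of its arcs realizes $d_c$. The Ma\~n\'e set $\cN(c)\subset M$ is the union of the bi-infinite semi-static curves. Let $\cR(c)\subset H^{-1}(E)$ be the set of points whose forward or backward orbit is semi-static. It is compact and upper semi-continuous in $c$.

We use standard weak KAM theory \cite{CI,Fa}. In particular, $B_c(x,\cdot)$ is a backward solution, $-B_c(\cdot,x)$ is a forward solution, and
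$$B_c(x,x')=\min_{z\in\cA(c)}\big(B_c(x,z)+B_c(z,x')\big).$$
If the number of static classes is finite and at least two, then $\cN(c)\ne\cA(c)$ \cite{CP}.

A primitive vector $m\in\Z^n$ is \emph{positive} for $c$ if $c-\ell m$ is interior to $\cK$ for small $\ell>0$. It defines the cylinder $M_m=\R^n/(2\Z^n\cap m^\perp)$ and the function $\tau=\la m,q\ra/2$ on it. A vector $v\in\R^n$ is \emph{admissible} for $(c,m)$ if some smooth $1$-form on $M_m$ is closed near the lift of $\cN(c)$, vanishes near $\tau=-\infty$ and equals $v$ near $\tau=+\infty$.

\begin{defi}
A class $c\in\partial\cK$ is \emph{free} if $\cN(c)\ne\cA(c)$. A \emph{sliding arc} is a path in $\partial\cK$ with free endpoints, contained in a translate of a linear space $W$, for which there is one $m$ such that, at each point $c$ of the path, $m$ is positive and all vectors of $W$ are admissible. A \emph{transition chain} is a finite concatenation of paths of free classes and of sliding arcs.
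\end{defi}

The next two propositions are proved in the appendices.

\begin{pro}\label{generic}
For almost every $V$ and all $c\in\partial\cK$, there are finitely many static classes, and $\cN(c)\setminus\cA(c)$ has zero two-dimensional Hausdorff measure.
\end{pro}

From now on $V$ is assumed to have this property.

\begin{pro}\label{shadow}
Let $\Gamma_i$, $i\in\Z$, be transition chains, each starting where the preceding one ends, and let $\varrho_i>0$. There are an orbit $z(t)$ in $H^{-1}(E)$ and increasing times $t_i\to\pm\infty$ such that $z(t)$ is within $\varrho_i$ of $\bigcup_{c\in\Gamma_i}\cR(c)$ for $t\in[t_i,t_{i+1}]$.
\end{pro}

Most of the paper is devoted to the following result.

\begin{theo}\label{chain}
Under the hypotheses of Theorem \ref{main}, with probability at least $1-\delta$, there are a free class $c_*$ and a family $\mathfrak T$ of KAM tori, with compact union of measure at least $1-\delta$, with the following property. For each $\cT\in\mathfrak T$ there is a sequence of consecutive transition chains which starts at $c_*$ and converges uniformly to the cohomology class of $\cT$.
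\end{theo}

\section{Normal form at each scale}
\subsection{Conventions}
Constants $C$ depend only on $n,\sigma,h,P,E$, and $\eps$ is small. A \emph{scale} is a number $K=2^j$, $j\ge0$. We attach to it
$$a=\eps w(K),\qquad N=\log(1/a),\qquad\Lambda=\log N,\qquad X=a^{-\vartheta},\qquad\lambda=K^{9/10}.$$
The exponents of $X$ and $K$ in our error terms depend only on $n$. We take $\vartheta=\vartheta(n)$ so small that these powers of $X$ are less than $a^{-1/200}$, and we put $\sigma_0=100/\vartheta$. Then $K^{100}\le X$. For $1\le t\le t'$ one has
\begin{equation}\label{w}
(t/t')^{\sigma+1+\log\log(et')}\le w(t')/w(t)\le(t/t')^{\sigma}.
\end{equation}

Small parameters will be taken from the sequence $s_b=\exp(-\Lambda^b)$, $b=1,2,\dots$, and large ones are their reciprocals. A positive number is \emph{moderate} if it lies between $s_b$ and $1/s_b$ for a constant $b$. We write $s_b\ll s_{b'}$ if $b-b'$ is a constant which is large enough for the argument at hand. Since $s_{b+1}=s_b^\Lambda$, the relation $s\ll t$ makes $s$ smaller than any fixed power of $t$. Only boundedly many parameters will be chosen. Any fixed positive power of $a$ is smaller than all of them.

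A scale is \emph{coarse} if $w(K)\ge\eps^{1/10}$, and \emph{fine} otherwise. At a fine scale $N\le\log^2K$, so moderate numbers are $K^{o(1)}$. With probability $1-o(1)$,
\begin{equation}\label{xi}
|\xi_k|\le(1+|k|)\log(1/\eps)\qquad\text{for all }k.
\end{equation}
The \emph{low modes} of a fine scale are the $\xi_k$ with $|k|\le\lambda$. A coarse scale has none. Probabilities at a given scale are conditional on its low modes, which are assumed to satisfy \eqref{xi}.

Let $\Omega$ be the compact set of unit vectors $\omega$ with
$$|\la l,\omega\ra|\ge\frac{|l|^{1-n}}{\log(1/\eps)\,\log^2(2+|l|)}\qquad\text{for all }l\in\Z^n\setminus\{0\}.$$
Its complement in the sphere has measure $o(1)$.

\subsection{Removal of the low modes}
At a coarse scale put $h_K=h$ and $\Phi_K=\mathrm{id}$. Let $D_K$ be a fixed neighborhood of $h^{-1}(E)$, and let $I_K(\omega)$ be the point of $h^{-1}(E)$ with outer normal $\omega$.

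\begin{lem}\label{nf}
At each fine scale there are points $I_K(\omega)$, $\omega\in\Omega$, a real analytic function $h_K$ on the union $D_K$ of the complex balls of radius $r_K=\lambda^{-n-1/10}$ about them, and a real analytic exact symplectic map $\Phi_K$ on $D_K\times\{|\mathrm{Im}\,\theta|\le1/\lambda\}$. They depend only on the low modes, and
\begin{enumerate}
\item $(h+\eps P+\eps V_{\le\lambda})\circ\Phi_K=h_K+O(a^3)$, where $V_{\le\lambda}$ is the sum of the low modes;
\item $h_K(I_K(\omega))=E$ and $\partial h_K(I_K(\omega))\in\R_+\omega$;
\item $h_K-h_{K/2}$ and $\Phi_K-\Phi_{K/2}$ are $O(a^{3/4})$ in $C^3$, and $I_K-I_{K/2}=O(a^{3/4})$.
\end{enumerate}
\end{lem}
\begin{proof}
In the coordinates $\Phi_{K/2}$ the Hamiltonian in (1) is $h_{K/2}+f$. The function $f$ consists of the previous remainder and the new low modes, so $|f|\le a^{4/5}$ by \eqref{w} and \eqref{xi}. At the first fine scale $f=\eps(P+V_{\le\lambda})$ and $a\ge\eps^{9/8}$, and the same bound holds.

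On the balls of radius $2r_K$ about the points $I_{K/2}(\omega)$, the definition of $\Omega$ gives $|\la l,\partial h_{K/2}\ra|\ge\lambda^{-n}$ for $0<|l|\le\lambda\log^3K$. Solve the homological equation for these harmonics, apply the time-one map of the solution, and add the mean of $f$ to the integrable part. On a domain smaller by a fixed factor, the new perturbation is at most $K^C|f|^2+\exp(-\log^3K/C)$. Two such steps give (1). Cauchy's estimates and the implicit function theorem give (2) and (3).
\end{proof}

Thus $h_K$ and $\Phi_K$ are $\eps^{1/2}$-close to $h$ and to the identity in $C^3$. Since $n\ge3$, we have $r_K\ge K^{-n+1/5}$.

\begin{lem}\label{tori}
The maps $\Phi_K(I_K(\omega),\cdot)$ converge in $C^1$ to a parametrization of a KAM torus $\cT_\omega\subset H^{-1}(E)$ of class $\lim I_K(\omega)$. If $G\subset\Omega$ is compact and its complement in the sphere has measure $o(1)$, then $\bigcup_{\omega\in G}\cT_\omega$ is compact and has normalized Liouville measure $1-o(1)$.
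\end{lem}
\begin{proof}
The first assertion follows from Lemma \ref{nf}. The difference of two consecutive maps $(\omega,\theta)\mapsto\Phi_K(I_K(\omega),\theta)$ extends to $\omega$-balls of radius $r_K/C$, with $C^1$ norm $O(a^{3/4})$. Hence its Lipschitz constant on $\Omega\times\T^n$ is at most $a^{1/2}$. So the limit differs from the unperturbed parametrization by a map with Lipschitz norm $o(1)$, and $(2n-1)$-dimensional measures are changed by a factor $1+o(1)$.
\end{proof}

\subsection{The remaining perturbation}
Let $Q(I,\theta)$ be the $q$-component of $\Phi_K$. Put $Z=\eps(V-V_{\le\lambda})\circ Q$ at a fine scale and $Z=\eps(P+V)$ at a coarse scale. From now on $I$ is real and, at a fine scale, lies in one of the balls of radius $r_K/2$. In $C^1$ we have
$$H\circ\Phi_K=h_K(I)+Z(I,\theta)+O(a^2),\qquad Z=\sum_lZ_l(I)e^{2\pi i\la l,\theta\ra}.$$

\begin{lem}\label{coef}
Outside an event of probability at most $a$, the bounds \eqref{xi} imply that for all such $I$
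\begin{equation}\label{Z}
\begin{gathered}
\|Z\|_{C^2}\le a^{3/4},\qquad\sum_{|l|>X}|Z_l|\le a^2,\\
|Z_l|+|l|^{-1}|\partial_IZ_l|\le s_3^{-1}a\,(K/|l|)^{10}\quad\text{for }|l|\ge K/N^2 .
\end{gathered}
\end{equation}
\end{lem}
\begin{proof}
The coarse case and the first bound follow directly from \eqref{w} and \eqref{xi}. At a fine scale $Z_l=\eps\sum_{|k|>\lambda}w(|k|)\xi_kc_{kl}$, where $c_{kl}=\int e^{2\pi i(\la k,Q\ra-\la l,\theta\ra)}d\theta$. Parseval's identity in the variable $q$ gives $\sum_{k\neq0}(|c_{kl}|^2+|k|^{-2}|\partial_Ic_{kl}|^2)\le C$. A shift of the contour by $1/(C\lambda)$ in the direction $k-l$ gives
\begin{equation}\label{ckl}
|c_{kl}|\le e^{-(|k|+|l|)/C\lambda}\qquad\text{unless }|l|/2\le|k|\le2|l|,
\end{equation}
and likewise for the derivatives in $I$, up to powers of $|k|$.

For $|l|\ge K/N^2$ it follows that $Z_l$ and $|l|^{-1}\partial_IZ_l$ are Gaussian with standard deviation at most $C\eps w(|l|/2)$. Under \eqref{xi} one also has $\|Z_l\|_{C^2}\le\eps w(|l|/2)N|l|^{n+4}$, which gives the second bound. Take a net of values of $I$ with mesh $(N|l|^{n+4})^{-1}$. By the Gaussian tail estimate, outside an event of probability $a$ both variables are at most $\eps w(|l|/2)\log(|l|/a)$ on the net, for all $l$. Together with \eqref{w} this gives the third bound.
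\end{proof}

We shall use an elementary fact about a Gaussian field $U$ and vectors $\phi_1,\dots,\phi_p$ of its Cameron--Martin space, whose norm we denote by $\|\cdot\|_*$. If an event meets each affine space $\{U+\sum b_i\phi_i\}$ in a set of $b\in\R^p$ of volume at most $v$, then
\begin{equation}\label{gauss}
\text{its probability is at most }v\prod\|\phi_i\|_* .
\end{equation}
Indeed, the conditional density of $b$ is bounded by the square root of the Gram determinant.

A \emph{bump of radius $r$} is a function $\phi((x-x_0)/r)$. Here $\phi$ is fixed, $0\le\phi\le1$, $\phi=1$ on the unit ball, $\phi=0$ outside the ball of radius $2$, and $|\hat\phi(\xi)|\le Ce^{-|\xi|^{1/2}}$.

\begin{lem}\label{cm}
Let $\LL\subset\Z^n$ be a primitive lattice of rank $d\le2$ whose nonzero vectors have length at least $K/N^2$. Let the rows of a matrix $\Pi$ form a basis of $\LL$ and have length at most $RK$, with $R$ moderate. For fixed $I$,
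\begin{equation}\label{U}
U(x)=a^{-1}\sum_{\nu\in\Z^d\setminus\{0\}}Z_{\Pi^t\nu}(I)\,e^{2\pi i\la\nu,x\ra}
\end{equation}
is a Gaussian field on $\T^d$, and every real $\phi$ with zero mean satisfies
$$\|\phi\|_*\le C\sum_\nu|\hat\phi_\nu|\,w(K)/w(4RK|\nu|).$$
\end{lem}
\begin{proof}
The coarse case is clear. At a fine scale, for $l\in\LL\setminus\{0\}$ let $f_l$ be the function $e^{2\pi i\la l,Q^{-1}(q)\ra}$ with its low modes deleted. The estimate \eqref{ckl} also holds for $Q^{-1}$. Hence $f_l$ has norm at most $C/w(2|l|)$ in the Cameron--Martin space of $V$. Moreover, for $l'\in\LL\setminus\{0\}$, the $l'$-th coefficient of $f_l\circ Q$ differs from $\delta_{ll'}$ by at most $C\lambda^ne^{-(|l|+|l'|)/C\lambda}$. This error matrix has norm less than $1/2$ on the space with norm $\sum|\phi_l|/w(2|l|)$. Inverting by a Neumann series, we find a combination of the $f_l$ whose addition to $V$ changes $U$ exactly by $\phi$, and which has the stated norm.
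\end{proof}

By \eqref{w}, trigonometric polynomials with bounded degree and coefficients have norm at most $R^{C\Lambda}$. A bump of moderate radius $s\le1/R$, minus its mean, has norm at most $s^{-C\Lambda}$.

\section{The resonant paths}
For $j\ge-1$ we use the scale $K=2^{\max(j,0)}$.

\begin{lem}\label{path}
For each $\omega\in\Omega$ there are primitive vectors $k_j$, consecutive ones being independent, and unit vectors $\omega_j\perp k_j,k_{j+1}$, $j\ge-2$. For $j\ge-1$ there is a path $\Theta_j\subset k_j^\perp$ from $\omega_{j-1}$ to $\omega_j$, made of two arcs of great circles, such that:
\begin{enumerate}
\item $k_{j-1},k_j,k_{j+1}$ have length at most $N^CK$. For $j\ge1$ the path $\Theta_j$ is within $K^{-n}$ of $\omega$. The point $\omega_{-2}$ does not depend on $\omega$.
\item For $\omega'\in\Theta_j$, the nonzero $l\in\Z^n$ with $|l|\le X$ and $|\la l,\omega'\ra|\le a^{1/50}$ span at most a plane and satisfy $|l|\ge K/N^2$.
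\item At the common vertex $\omega'$ of the two arcs, $|\la l,\omega'\ra|\ge a^{1/100}$ for all $l\notin\Z k_j$ with $|l|\le X$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $k_{-2},k_{-1}$ be two coordinate vectors. Choose orthonormal $e_0,e_1\perp\omega$ with $e_0\perp k_{-1}$. Write $l^\perp$ for the projection of $l$ to $\omega^\perp$. The lattice
\begin{equation}\label{lattice}
\{(l^\perp/K,\ K^{n-1}\la l,\omega\ra):l\in\Z^n\}
\end{equation}
is unimodular, and its nonzero vectors have length at least $N^{-2}$ because $\omega\in\Omega$. So its covering radius is at most $N^{2n}$ \cite{Ca}. For $j\ge0$ take a lattice point within $N^{2n}$ of $(N^{2n+1}e_{j\bmod2},0)$, and let $k_j$ be the primitive vector in the direction of the corresponding $l$. The unit vector $k_j/|k_j|$ is $O(1/N)$-close to $e_{j\bmod2}$, and its product with $\omega$ is $O(K^{-n}/N)$. Hence $k_j^\perp\cap k_{j+1}^\perp$ passes within $O(K^{-n}/N)$ of $\omega$.

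There are at most $X^C$ subspaces defined by integer vectors of length at most $X^2$, and the nonzero angles between them are at least $X^{-C}$. So we can choose $\omega_j$ at distance at least $X^{-C}$ from all $l^\perp$ with $|l|\le X^2$ and $l\notin\R k_j+\R k_{j+1}$. For $j\ge0$ we take it within $(4K)^{-n}$ of $\omega$.

Consider a subspace $W\subset k_j^\perp$ defined by two further independent vectors of length at most $X$. Both endpoints of $\Theta_j$ are $X^{-C}$-far from $W$. If the arc from an endpoint to a vertex passes within $\varrho$ of $W$, then the vertex is within $\varrho X^C$ of the hyperplane of $k_j^\perp$ spanned by $W$ and that endpoint. By comparing volumes we find a vertex, within $K^{-n}$ of $\omega$ if $j\ge1$, which satisfies (3) and for which both arcs stay $a^{1/100}$-far from every such $W$. This gives the first claim of (2). For the second, $|\la l,\omega\ra|\le2|l|K^{-n}$ when $j\ge1$, and we use the definition of $\Omega$.
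\end{proof}

All choices can be made from fixed countable lists, so they are measurable in $\omega$. For $\omega'\in\Theta_j$ let $I_K(\omega')$ be the point of $\{h_K=E\}$ with normal $\omega'$. At a fine scale it lies within $CK^{-n}$ of $I_K(\omega)$, well inside $D_K$. We also regard $\Theta_j$ as the path formed by these points.

\section{Non-degeneracy of the averaged systems}
Let $I^\times$ be a point of $\Theta_j$. Let $\LL$ be either $\Z k_j$, or a primitive lattice of rank two which contains $k_j$ and is orthogonal to $\partial h_K(I^\times)$. Choose $\Pi$ as in Lemma \ref{cm}, with first row $k_j$. The \emph{averaged system} is
$$\tfrac12\la Ay,y\ra+U(x),\qquad A=K^{-2}\,\Pi\,\partial^2h_K(I^\times)\,\Pi^t,\qquad(y,x)\in\R^d\times\T^d,$$
where $U$ is given by \eqref{U} at $I^\times$. The norms of $A$ and $A^{-1}$ have moderate bounds. Under \eqref{Z}, $\|U\|_{C^3}\le s_4^{-1}$.

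Let $\bar\alpha$ be its Mather function, so that $\min\bar\alpha=\bar\alpha(0)=\max U$. For $e\ge\max U$ let $d_e$ be the distance on $\R^d$ defined by the Jacobi length
$$\int\rho_e(x)\la A^{-1}\dot x,\dot x\ra^{1/2}dt,\qquad\rho_e=\sqrt{2(e-U)}.$$
The \emph{$y$-defect} of a closed curve of class $g\in\Z^d$ is its Jacobi length minus $\la y,g\ra$. A vector $y$ belongs to $\cS_e=\{\bar\alpha\le e\}$ if and only if all $y$-defects are nonnegative. This in turn holds if and only if there is a \emph{subsolution}, that is, a function $u$ which is $1$-Lipschitz for $d_e$ and satisfies $u(x+g)=u(x)+\la y,g\ra$. Given $u$, the defect of a path is its length minus the increment of $u$.

\begin{defi}
The averaged system is \emph{$R$-regular} if $\|A^{\pm1}\|$, $\|U\|_{C^3}$ and $\|\Pi\|/K$ are at most $R$ and the following holds. If $d=1$, then $|\hat U_1|\ge1/R$. If $d=2$, then
\begin{enumerate}
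\item[(N)] at each point, $|\partial U|\ge1/R$ or $\|(\partial^2U)^{-1}\|\le R$;
\item[(P)] for every parameter $s\ll1/R$ in use, every $e\in[\max U,3R^2]$ and every $y\in\cS_e$, there are no twelve closed curves in $\T^2$ with diameter at least $1/4$, Euclidean length at most $1/s$ and $y$-defect at most $s^{\Lambda^2}$, each of which has a point at Euclidean distance at least $s$ from the preceding ones.
\end{enumerate}
\end{defi}

By (P), any family of closed curves with these three bounds lies in the $s$-neighborhood of at most eleven of its members.

\begin{lem}\label{metric}
Let $d=2$. Assume the bounds by $R$ and {\rm(N)}, and let $\max U\le e\le3R^2$. The critical points of $U$ are $R^{-C}$-separated, and $\rho_e\ge R^{-C}\mathrm{dist}(\cdot,\mathrm{Crit}\,U)$. Any two points $x,x'$ are joined by a shortest path of Euclidean length at most $R^C(1+d_e(x,x'))$. The numbers $\|g\|=\min_xd_e(x,x+g)$ lie between $R^{-C}|g|$ and $R^C|g|$.
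\end{lem}
\begin{proof}
Condition (N) gives the separation and $|\partial U|\ge R^{-C}\mathrm{dist}(\cdot,\mathrm{Crit}\,U)$. Since $e-U\ge0$, one has $|\partial U|\le R\rho_e$, so $\rho_e$ is $R$-Lipschitz and has the stated lower bound. The bounds on $\|g\|$ follow.

On a small ball of radius $r$ about a critical point, $\rho_e$ is at most $R^C$ times its minimum over the annulus of radii $r/2$ and $r$. Compare a shortest path with the segment between its first and last visits to the ball. We find that its Euclidean length in the annulus is at most $R^Cr$. Sum over dyadic $r$ and over the at most $R^C(1+d_e)$ critical points which it approaches. Elsewhere $\rho_e\ge R^{-C}$. The case $e=\max U$ follows by passing to the limit.
\end{proof}

For $y\in\cS_e$, $g$ primitive and $i\ne0$ we also have
\begin{equation}\label{hopf}
\min_\pm\big(d_e(x,x\pm g)\mp\la y,g\ra\big)\le d_e(x,x+ig)-i\la y,g\ra .
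\end{equation}
Indeed, if $|i|\ge2$, a plane path from $x$ to $x+ig$ contains two points differing by $g$ \cite{Ho}. Deleting the arc between them changes $i$ by one, shortens the path by at least $\|g\|$ and does not increase its defect. We repeat until $|i|=1$.

\begin{lem}\label{regular}
Let $R'$ be moderate and $\|\Pi\|\le R'K$. There is a moderate $R$ such that each of the following events, intersected with \eqref{Z}, has probability at most $1/R'$:
\begin{enumerate}
\item the averaged system of $\Z k_j$ is not $R$-regular at some point of $\Theta_j$;
\item the averaged system of a given double resonance on $\Theta_j$ is not $R$-regular.
\end{enumerate}
\end{lem}
\begin{proof}
Enlarge $R'$ so that it exceeds the moderate bounds above, and let $t\ll1/R'$.

(1) By \eqref{Z}, the curve described by $\hat U_1\in\mathbb C$ along $\Theta_j$ has length at most $R'^{C}$. At each point, Lemma \ref{cm} and \eqref{gauss} bound the probability of $|\hat U_1|\le2t$ by $R'^{C\Lambda}t^2$. A net of $R'^C/t$ points gives the claim.

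(2) Similarly, $(\partial U,\partial^2U)(x)$ has density at most $R'^{C\Lambda}$. If (N) fails for $R=1/t$, then at some point of a $t$-net both $|\partial U|$ and $|\det\partial^2U|$ are at most $R'^Ct$. This has probability at most $R'^{C\Lambda}t^{1/2}$.

Now assume (N), fix $s$ and put $\delta=s^{\Lambda^2}$. Adding a constant to $U$ only shifts $e$. We add an independent standard Gaussian constant, so that bumps themselves lie in the Cameron--Martin space, and we may suppose that it is at most $R$ in absolute value.

Suppose that $\gamma_1,\dots,\gamma_{12}$ violate (P). Within $s/2$ of the distinguished point of $\gamma_i$ there is a point of $\gamma_i$ which is $s/10$-far from $\mathrm{Crit}\,U$. Put there a bump $\phi_i$ of radius $s/100$, centered on a fixed grid of mesh $s^2$. The matrix
$$\mathsf M_{ij}=\int_{\gamma_i}\phi_j\,\rho_e^{-1}\la A^{-1}\dot x,\dot x\ra^{1/2}dt$$
is triangular, with entries at most $s^{-3}$ and diagonal entries at least $s^2$. So $\|\mathsf M^{-1}\|\le s^{-70}$. Split the event according to the centers of the bumps, the value of $\mathsf M$ up to $s^{80}$, and the value of $(e,y)$ up to $\delta^3$. There are at most $\delta^{-10}$ cases.

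Suppose that $U$ and $U'=U+\sum b_j\phi_j$ fall in the same case. The curves $\gamma_i$ have nonnegative defect for $(U',e',y')$. Bound $\rho'_{e'}$ by the tangent line of the square root on the supports of the bumps, and by $\rho_e+\sqrt{2|e-e'|}$ elsewhere. This gives $(\mathsf Mb)_i\le C\delta$. Symmetrically $(\mathsf M'b)_i\ge-C\delta$. Hence $|\mathsf Mb|\le C\delta+Cs^{80}|b|$, and so $|b|\le\delta s^{-71}$. By \eqref{gauss} the total probability is at most $\delta^{-10}\delta^{12}s^{-C\Lambda}\le\delta$. Finally we sum over the boundedly many values of $s$.
\end{proof}

\section{Comparison of actions}
In this section \eqref{Z} holds and the averaged system at $I^\times$ is $R$-regular. Let $\eta\ll1/R$ and $\zeta=\eta^{100}$. A \emph{base point} is a point $I_0$ with $|I_0-I^\times|\le a^{1/3}$ whose frequency $\omega^0=\partial h_K(I_0)$ satisfies $|\Pi\omega^0|\le a^{3/5}$ and
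\begin{equation}\label{D}
|\la l,\omega^0\ra|\ge|l|\sqrt a/\zeta\qquad\text{for }l\notin\LL,\ |l|\le K/\zeta .
\end{equation}
For $d=2$, condition \eqref{D} is automatic by Lemma \ref{path}(2).

Fix a base point. Let $S$ be a function on $\R^n$ whose differential has the graph $\Phi_K(I_0,\cdot)$, and put $x(q)=\Pi\,Q(I_0,\cdot)^{-1}(q)$. For a curve $\gamma$ in $\R^n$ define its normalized action and duration by
$$\hat A(\gamma)=\frac K{\sqrt a}A_{dS}(\gamma),\qquad T(\gamma)=K\sqrt a\int_\gamma dt .$$
The \emph{slice} through $I_0$ consists of the classes
\begin{equation}\label{slice}
c=I_0+\frac{\sqrt a}K\,\Pi^ty,\qquad y\in\R^d.
\end{equation}
For such a class, $Ka^{-1/2}A_c(\gamma)$ equals $\hat A(\gamma)-\la y,\Delta x\ra$ up to the increment of a $\Z^n$-periodic function. Here and below $\Delta$ denotes the increment along $\gamma$. Put $\hat e=(E-h_K(I_0)-Z_0(I_0))/a$.

\begin{lem}\label{compare}
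Let $e=\bar\alpha(y)\le2R^2$. The class \eqref{slice} is interior to $\cK$ if $e<\hat e-\eta$, and is outside $\cK$ if $e>\hat e+\eta$. If it lies on $\partial\cK$, then:
\begin{enumerate}
\item for every curve $\gamma$, every $e'\in[e,e+1]$ and every $v$ which is $1$-Lipschitz for $d_{e'}$,
$$\hat A\ge\Delta(v\circ x)-(e'-e)T-\eta(1+T),\qquad\hat A\ge\int_\gamma(e-U\circ x)\,dT-\eta(1+T);$$
\item for all $q,q'\in\R^n$ there is a curve from $q$ to a point of $q'+(2\Z^n\cap\ker\Pi)$ with $\hat A\le(1+\eta)\,d_e(x(q),x(q'))+\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
Call $l\notin\LL$ \emph{fast} if $|l|\le X$ and $|\la l,\omega^0\ra|\ge|l|\sqrt a/\zeta$. By Lemma \ref{path}(2), the vectors with $|l|\le X$ and $|\la l,\omega^0\ra|\le a^{1/40}$ lie in a lattice of rank at most two and are $K/N^2$-separated. So \eqref{Z} and \eqref{D} give, at $I_0$,
\begin{equation}\label{fast}
\sum_{l\text{ fast}}\frac{(K+|l|)|Z_l|}{|\la l,\omega^0\ra|}\le R^C\zeta\sqrt a,\qquad\sum_{l\notin\LL\text{ not fast}}|Z_l|\le\zeta a .
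\end{equation}

\emph{Lower bound.} Mollify $v$ at scale $\zeta$. Let $\chi$ solve $\la\omega^0,\partial\chi\ra=-\sum_{\rm fast}Z_le^{2\pi i\la l,\theta\ra}$, and put $f=\sqrt aK^{-1}v(\Pi\theta)+\chi(\theta)$. Then $|df|\le R^C\sqrt a$ and $|\partial^2f|\le a^{1/3}$. So $\Phi_K$ maps $\{I=I_0+df\}$ to the graph of a differential $du$, and $u-S=f\circ Q(I_0,\cdot)^{-1}+O(R^Ca)$. By Taylor's formula and \eqref{fast}, on this graph
$$(H-E)/a=\tfrac12\la A\,dv,dv\ra+U-\hat e+O(R^C\zeta).$$
The inequality $L+E-du(\dot q)\ge E-H(du,q)$ now gives
\begin{equation}\label{low}
\hat A\ge\Delta(v\circ x)+(\hat e-e')T-\zeta^{1/3}(1+T).
\end{equation}
For $v=0$ it gives the same estimate with $\int(\hat e-U)dT$ in place of $(\hat e-e')T$.

\emph{Upper bound.} A \emph{step} is a curve $q(t)=Q(I,\theta+t\,\partial h_K(I))$, where $I=I_0+J$ and $|J|\le R^C\sqrt a$, of normalized duration at most $\zeta^{1/2}$. Let $p(t)$ be the corresponding momentum. Then $\dot q-\partial_pH=O(a^{3/4})$, so $L=\la p,\dot q\ra-H+O(a^{3/2})$. Moreover $\int(p\,dq-dS)=\la J,\Delta\theta\ra+O(|J|^2)$. Along a step each fast harmonic has frequency at least $|\la l,\omega^0\ra|/2$. Hence \eqref{fast} gives
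$$\hat A=\int\Big(\frac{\la\partial^2h_K(I_0)J,J\ra}{2a}+\hat e-U\Big)dT+O(R^C\zeta).$$
For $J=\sqrt aK^{-1}\Pi^tA^{-1}\dot x$ the first term is $\frac12\la A^{-1}\dot x,\dot x\ra$ and the slow velocity is $\dot x$, up to $O(a^{1/20})$. So any path $x(T)$ with speed at most $R^C$ can be followed by steps of duration $\zeta^{1/2}$, along an inscribed polygon, with
\begin{equation}\label{up}
\hat A\le\int\big(\tfrac12\la A^{-1}\dot x,\dot x\ra-U+\hat e\big)dT+\zeta^{1/3}(1+T).
\end{equation}

Apply \eqref{low} to a subsolution for $y$, apply \eqref{up} to a $y$-minimizing orbit of the averaged system, and let $T\to\infty$. We get $|(\alpha(c)-E)/a-(e-\hat e)|\le\zeta^{1/3}$. This proves the first assertion and (1).

For (2), follow the shortest path of Lemma \ref{metric} (a segment if $d=1$) with the speed of energy $e+\zeta^{1/4}$. This takes time at most $R^C\zeta^{-1/8}(1+d_e)$, and its action exceeds $d_e$ by at most $R^C\zeta^{1/8}(1+d_e)$. It remains to adjust the fast angles.

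The characters of the torus $\ker\Pi/(\Z^n\cap\ker\Pi)$ are the classes of $\Z^n/\LL$. By \eqref{D} and Lemma \ref{path}(2), each nonzero character of norm at most $K/(2\zeta)$ has normalized frequency at least $R^{-C}/\zeta$. We use the transference theorem \cite{Ca}: if the polar of a symmetric convex body contains no nonzero vector of the dual lattice, then the lattice translates of a fixed dilate of the body cover the space. It shows that the linear flow is $C\zeta/K$-dense in the fibers, also modulo $2\Z^n$, after normalized time $R^C\zeta$. So one step with $J=0$, followed by one with a suitable $|J|\le\sqrt a$, ends exactly in $q'+(2\Z^n\cap\ker\Pi)$. Together they cost at most $R^C\zeta^{1/2}$.
\end{proof}

\begin{defi}
A point $y$ is \emph{flat} if there are parameters $\delta\ll\ell\ll1/R$ and a primitive $\nu\in\Z^d$, with $|\nu|\le\ell^{-1/2}$, such that $\bar\alpha(y\pm\ell\nu)\le\bar\alpha(y)+O(\delta)$.
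\end{defi}

\begin{lem}\label{free}
Let the class \eqref{slice} lie on $\partial\cK$, with $\bar\alpha(y)\le2R^2$. If $y$ is flat and $\eta\ll\delta$, then $c$ is free, and the rotation vectors of all $c$-minimizing measures are orthogonal to $\Pi^t\nu$.
\end{lem}
\begin{proof}
We claim that every closed curve in $\T^n$ with sufficiently small action $A_c$ has a class $z$ with $\la\nu,\Pi z\ra=0$. By closing up recurrent orbits, this gives the assertion on measures. It also shows that a point of $\cA(c)\subset M$ and its translate by $z$ lie in different static classes when $\la\nu,\Pi z\ra$ is odd. So $c$ is free.

Suppose the claim fails. After changing the sign of $\nu$ we have such a curve $\gamma$ with $\la\nu,\Pi z\ra\ge1$. A subsolution of $H\le E$ in the class $c$ gives a function $\hat u$ on $\R^n$ with $\Delta\hat u\le\hat A$ along all curves, and with $\hat u(q+z')=\hat u(q)+\la y,\Pi z'\ra$ for $z'\in\Z^n$. On every arc of $\gamma$ we have $\hat A\le\Delta\hat u+\eta$. By Lemma \ref{compare}(2), up to an error $\eta$, the function $\hat u$ depends only on $x$ and is $(1+\eta)$-Lipschitz for $d_e$, where $e=\bar\alpha(y)$.

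Let $v$ be a subsolution for $y+\ell\nu$ at the level $e+O(\delta)$, and put $\psi=\hat u-v\circ x$. Modulo $\ell$ and up to $O(\eta)$, the function $\psi$ is an $R^C$-Lipschitz function of $x\in\T^d$. Along $\gamma$ it drops by at least $\ell$. By Lemma \ref{compare}(1) it drops by at most $C\delta(1+T)$ on an arc of duration $T$.

Choose $\delta\ll s\ll\ell$ and take $p=\lfloor\ell^{-2}\rfloor$ levels of $\psi$, spaced by $\ell/p$, which $\gamma$ crosses. For each level, $\gamma$ stays within $s$ of it during a time at least $s^{-3}$. By the pigeonhole principle it contains there an arc with $1\le T\le Cs^{-2}$ and $\Delta x=g+O(s)$, $g\in\Z^d$. On this arc $\Delta\psi=-\ell\la\nu,g\ra+O(R^Cs)$. Hence $\la\nu,g\ra=0$ and $\hat A\le\la y,g\ra+R^Cs$.

If $g=0$, the second inequality of Lemma \ref{compare}(1) gives a point of the arc where $\rho_e\le R^C\sqrt s$. For $d=1$ this happens at all $p$ levels. Two of these points are within $1/p$ of each other in $\T$. Since $\rho_e$ is $R$-Lipschitz, the values of $\psi$ at them differ, modulo $\ell$, by at most $R^C/p^2$. This is less than half the spacing of the levels, a contradiction.

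For $d=2$ such a point is within $R^C\sqrt s$ of a critical point, so $g=0$ for at most $R^C$ levels. At each other level, Lemma \ref{compare}(1), applied to the distance from the initial point $x$ of the arc, gives $d_e(x,x+g)\le\la y,g\ra+R^Cs$. By \eqref{hopf} we may take $g$ primitive. We obtain a closed curve through $x$ with Euclidean length at most $1/\ell$ and defect at most $R^Cs$. Along it both $\hat u$ and $v$ increase by $\la y,g\ra$. So both follow the arc length up to $R^Cs$, and $\psi$ is constant up to $R^Cs$. The curves belonging to different levels are therefore $\ell^4$-separated. This contradicts (P).
\end{proof}

For $d=2$ write $\Delta_y(g)=\|g\|-\la y,g\ra$ for the least defect in the class $g$.

\begin{lem}\label{gap}
Let $d=2$ and $\eta\ll e_*\ll t_0\ll1/R$. Let the class \eqref{slice} lie on $\partial\cK$, with $\max U+e_*/2\le\bar\alpha(y)\le2R^2$. Suppose that two independent classes $g_\pm$ satisfy $|g_\pm|\le R^C$ and $\Delta_y(g_\pm)\le R^Ct_0$ at the level $e=\bar\alpha(y)$. Then all vectors of the plane $\R\LL$ are admissible for $(c,m)$, for every primitive $m\in\LL$.
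\end{lem}
\begin{proof}
Let $u$ be a subsolution for $y$, and let $Y\subset\R^2$ be the union of all lifts of two shortest closed curves in the classes $g_\pm$. The components of $\R^2\setminus Y$ have diameter at most $R^C$. Modulo $2\Z^2$, any point of $Y$ can be joined to any other by a path in $Y$ which respects the orientations, has Euclidean length at most $R^C$ and has defect at most $R^Ct_0$.

Consider a bi-infinite semi-static curve of $c$. By Lemma \ref{compare}(2), each of its arcs satisfies $\hat A\le\Delta(u\circ x)+R^C$. If both endpoints project to $Y$, then $\hat A\le\Delta(u\circ x)+R^Ct_0$. By Lemma \ref{compare}(1), $\hat A\ge e_*T/4-1$, so the projection of the curve is unbounded in both directions.

Any point $x_0$ of this projection thus lies on an arc with endpoints $x_\pm\in Y$ and with $\hat A\le R^C$, $T\le R^C/e_*$. Lemma \ref{compare}(1) gives
$$d_e(x_-,x_0)+d_e(x_0,x_+)\le u(x_+)-u(x_-)+R^Ct_0 .$$
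Closing up along $Y$, with one extra full turn, we put $x_0$ on a closed curve of Euclidean length at most $R^C$ and defect at most $R^Ct_0$. Apply (P) with $t_0\ll s\ll1/R$. All these curves lie in a set of area at most $R^Cs<1$. So $x(\cN(c))$ misses a disk in $\T^2$.

The map $x$ sends $M_m$ properly onto a two-dimensional cylinder. On this cylinder, for each $v\in\R^2$, there is a $1$-form which vanishes near one end, equals $\la v,dx\ra$ near the other, and is closed outside one lift of the disk. Pull it back. Since $\la v,dx(q)\ra-\Pi^tv$ is exact, adding an exact form makes it equal to $\Pi^tv$ near $\tau=+\infty$.
\end{proof}

\section{Crossing a double resonance}
Let $d=2$ and let the averaged system be $R$-regular. For $e>\max U$ the Jacobi metric is Riemannian, and we use Hedlund's theorem \cite{He,Ba}. It says that $\|\cdot\|$ is the restriction of a norm, and that the lifts of a shortest closed geodesic in a primitive class are disjoint minimizing lines. So the face $F(g)=\{y\in\cS_e:\Delta_y(g)=0\}$ is not empty. A shortest path which meets such a line twice is contained in it.

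The resonance $k_j$ corresponds to the classes $g=(0,\pm1)$. Their faces can be far too short for Lemma \ref{free}. The next lemma shows that a flat point can always be found nearby.

\begin{lem}\label{edge}
Given $t_0\ll1/R$, there is $t_4\ll t_0$ with the following property. Let $\max U<e\le R^2$, $g=(0,\pm1)$ and $y_0\in F(g)$.
\begin{enumerate}
\item There is a flat point of $\partial\cS_e$ within $t_0$ of $y_0$. Its parameters $\ell,\delta$ belong to a bounded list which does not depend on $e$.
\item If $F(g)$ has length at most $t_4$, there are independent classes $g_\pm$ with $|g_\pm|\le R^C$ and $\Delta_{y_0}(g_\pm)\le t_0$, whose sum is a positive multiple of $g$.
\end{enumerate}
\end{lem}
\begin{proof}
With a large constant $p$, choose
$$t_0\gg t_1\gg t_2\gg\beta_p\gg\dots\gg\beta_1\gg t_3\gg t_4 .$$
Flat points will come from the following observation.

$(*)$ \emph{Let $y,y'\in\cS_e$ with $|y-y'|\ge\ell$. Let $g'\ne0$ satisfy $|g'|\le R^C$ and $\Delta_y(g'),\Delta_{y'}(g')\le C\delta$, where $\delta\ll\ell\ll1/R$. Then $\partial\cS_e$ has a flat point within $\ell$ of $y$.}

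Indeed, the segment $[y,y']$ lies in $\cS_e$, within $C\delta$ of a supporting line with the rational direction $g'^\perp$, and $\bar\alpha$ is $R^C$-Lipschitz.

Now let $g$ be any primitive class with $|g|\le R^C$, and let $y\in F(g)$. Let $\gamma\subset\R^2$ be a lift of a shortest closed geodesic of class $g$. Complete $g$ to a basis $(g,f)$ of $\Z^2$.

\emph{Step 1: descent.} Suppose $d_e(\gamma,\gamma+f)\le t_2$. Cutting the closed geodesic at the two close points gives $g=g_++g_-$, where $g_\pm$ form a basis and $\|g_+\|+\|g_-\|\le\|g\|+2t_2$. So $\Delta_y(g_\pm)\le2t_2$, which gives (2) in this case. The shorter class, say $g_+$, has norm at most $\frac23\|g\|$. If $F(g_+)$ is farther than $t_1$ from $y$, then $(*)$ applies. Otherwise we replace $g$ by $g_+$, replace $y$ by the nearest point of $F(g_+)$, and start again. This can happen at most $C\log R$ times, so $y$ moves by less than $t_0/2$.

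We may therefore assume $d_e(\gamma,\gamma+f)>t_2$. By $(*)$ we may also assume that $F(g)$ has length at most $t_4$.

\emph{Step 2: short crossings.} Let $u$ be a subsolution for $y$, put $T=\|g\|$, and parametrize $\gamma$ by $u(\gamma(t))=t$. Let
$$D(t,t')=d_e(\gamma(t),\gamma(t')+f)-(t'-t+\la y,f\ra)$$
be the least defect of a crossing of the strip between $\gamma$ and $\gamma+f$. It is nonnegative, nondecreasing in $t$, nonincreasing in $t'$, and $2$-Lipschitz in each variable.

A closed curve of class $qf+ig$ with $q>0$ crosses $q$ strips, so its defect is at least $q\inf D$. Hence $y+(\inf D)\nu\in F(g)$, where $\la\nu,g\ra=0$ and $\la\nu,f\ra=1$. So $\inf D\le t_4$, and the same holds for crossings in the opposite direction.

Take two such opposite crossings, each with defect at most $2t_4$, and join them along the two lines. We get a closed curve whose class is a positive multiple of $g$. By \eqref{hopf}, for each point $x$ of these crossings a shortest path from $x$ to $x+g$ has defect at most $4t_4$. By (P), these loops lie in the $t_3$-neighborhood of eleven of them. Each lift of such a loop stays in one closed strip, so only boundedly many lifts of the eleven loops come within $t_3$ of our strip.

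By connectedness, boundedly many of these lifts form a chain from $\gamma$ to $\gamma+f$ in which neighbors come within $2t_3$. Follow each for at most one period and jump to the next. This gives, from any point of $\gamma$, a crossing with length at most $CT$ and defect at most $\beta_1$. The same holds in the opposite direction. Closed up along the lines, two such crossings have classes $\pm f+i_\pm g$ with $i_++i_->0$. This completes the proof of (2).

\emph{Step 3: the earliest arrival.} For $\beta_1\le\beta\le t_2$ let $\varphi_\beta(t)=\min\{t':D(t,t')\le\beta\}$. This map is nondecreasing, commutes with translation by $T$, and satisfies
\begin{equation}\label{range}
-\beta\le\varphi_\beta(t)-t+\la y,f\ra\le CT .
\end{equation}
Its translation number $r(\beta)$ is nonincreasing in $\beta$. We claim that for $\beta=\beta_b$ and $\beta'=\beta_{b+1}$ there is a class $g'=qf+ig$ with
\begin{equation}\label{frac}
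1\le q\le12,\qquad\|g'\|\le CT,\qquad\Delta_y(g')\le36\beta',\qquad r(3\beta')\le iT/q\le r(\beta).
\end{equation}

Put $\tau_1=0$ and $\tau_{k+1}=\beta'+\max\{t:\varphi_{\beta'}(t)\le\varphi_\beta(\tau_k)\}$. Suppose that $\tau_{13}<T$. Consider the shortest crossings from $\gamma(\tau_k)$ to $\gamma(\varphi_\beta(\tau_k))+f$, $k\le12$, and their translates by $\Z g$. Any two of them are at $d_e$-distance at least $\beta'/10$. Otherwise we could start on the later one and finish on the earlier one with defect at most $\beta'$, contrary to the definition of the $\tau_k$. Each crossing lies in the strip and has a point $t_2/2$-far from its boundary. Closed up along $\gamma+f$, the twelve crossings therefore violate (P).

So $\tau_{13}\ge T$. Put $\hat\varphi=\varphi_\beta(\tau_k)$ on $[\tau_k,\tau_{k+1})\cap[0,T)$, and extend it by $\hat\varphi(t+T)=\hat\varphi(t)+T$. Then $\hat\varphi$ is nondecreasing and $\varphi_{3\beta'}\le\hat\varphi\le\varphi_\beta$. It takes at most twelve values modulo $T$, so $\hat\varphi^q(t)=t+iT$ for some $t$ and some $q\le12$. The corresponding $q$ crossings form a closed curve, which proves \eqref{frac}.

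\emph{Step 4: a plateau.} By \eqref{range} the fractions $i/q$ take boundedly many values. If $p$ is large, the same value occurs for two indices $b<b'$ whose difference is as large a constant as we wish. Since $r$ is monotone, we obtain a class $g'=qf+ig$ and parameters $\delta\ll\beta$ with $\Delta_y(g')\le36\delta$ and $r(\beta)=iT/q$. Define $\nu'$ by $\la\nu',q'f+i'g\ra=iq'-qi'$. We show that $y+\beta^2\nu'\in\cS_e$. Since $\la\nu',g'\ra=0$, the observation $(*)$ then proves (1).

Consider a closed curve of class $z=q'f+i'g$ with defect $\mathsf d$ and $\la\nu',z\ra>0$. We need $\mathsf d\ge\beta^2\la\nu',z\ra$. If $q'\le0$, then $-z$ is a nonnegative combination of $g$ and $g'$. So $\la y,z\ra\le0$ and $\mathsf d\ge\|z\|$, which suffices.

If $q'>0$, let $\gamma(t_k)+kf$ be the first point of the lifted curve on $\gamma+kf$. Then $t_{k+q'}=t_k+i'T$, and the numbers $D_k=D(t_k,t_{k+1})$ have sum at most $\mathsf d$ over a period. At most $\mathsf d/\beta$ of them exceed $\beta$, and for these $t_{k+1}-t_k\ge r(\beta)-CT-D_k$ by \eqref{range}. For the others $t_{k+1}\ge\varphi_\beta(t_k)$, so a run of $k$ such steps advances by at least $kr(\beta)-T$. Averaging over many periods, we get $i'T\ge q'r(\beta)-CT\mathsf d/\beta$. This means $\la\nu',z\ra\le C\mathsf d/\beta$, as required.
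\end{proof}

Let $[I]$ denote the radial projection of $I$ to $\partial\cK$ from the minimum point of $h$. If $|h_K(I)-E|\le Ca^{3/4}$, then $H=E+O(a^{3/4})$ on the Lagrangian graph $\Phi_K(I,\cdot)$, which has class $I$. Hence $[I]-I=O(a^{3/4})$. Put
$$c(I,y)=\big[I+\sqrt aK^{-1}\Pi^ty\big].$$
This class has the form \eqref{slice}, with the same $y$ and a base point $I+O(a^{3/4})$. By Lemma \ref{free}, a path of flat points $y$ and of base points $I$ gives a path of free classes.

\begin{pro}\label{cross}
Let $\Pi\,\partial h_K(I)=0$, $|I-I^\times|\le a^{2/5}$ and $|h_K(I)-E|\le a^{3/4}$. Let $\max U+1\le\bar\alpha(y^*)\le R^2$. Suppose that $\partial\cK$ contains the segment with endpoints $c(I,y^*)\pm\sqrt a\,k_j/(RK)$. Then a transition chain within $a^{1/3}$ of $I^\times$ joins $c(I,y^*)$ to $[I^\times]$.
\end{pro}
\begin{proof}
Fix $t_0\ll1/R$. Take $e_*$ much smaller, in the sense of $\ll$, than all parameters of Lemma \ref{edge}, and take $\eta\ll e_*$.

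Let $e^*=\bar\alpha(y^*)$ and $\nu=(1,0)$. By Lemma \ref{compare}, $\bar\alpha(y^*\pm\nu/R)=e^*+O(\eta)$. So $y^*$ is flat. A subgradient of $\bar\alpha$ at $y^*$ has first component $O(R\eta)$ and norm at least $R^{-C}$. Hence $\Delta_{y^*}(g)\le R^C\eta$ for one of the classes $g=(0,\pm1)$. The segment from $I$ to $I^\times$ consists of base points with $h_K=E+O(a^{3/4})$, so we may replace $I$ by $I^\times$.

Divide $[\max U+e_*,e^*]$ into intervals shorter than $\eta$. Call a division point $e$ \emph{wide} if the face $F(g)$ of $\cS_e$ is longer than $t_4$, and \emph{narrow} otherwise. Its \emph{anchor} is the midpoint of $F(g)$ in the wide case, and the point given by Lemma \ref{edge}(1) in the narrow case. Anchors are flat. By convexity, $\cS_e$ moves by at most $\eta^{1/2}$ when $e$ changes by $O(\eta)$. We join the classes $c(I^\times,\cdot)$ of consecutive anchors, treating $y^*$ as an additional wide anchor at the level $e^*$.

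Suppose both anchors are wide. The segment between them is $O(\eta^{1/2})$-close to the supporting line of $\cS_e$ defined by $g$. So $\bar\alpha\ge e-R^C\eta^{1/2}$ on it, and by convexity all its points are flat in the direction $\nu$.

Suppose one of the two levels, $e$, is narrow. Take $y_0$ and $g_\pm$ from Lemma \ref{edge}. Since $g$ lies strictly between $g_+$ and $g_-$, every point which is $O(\eta^{1/2})$-close both to $\cS_e$ and to that supporting line is within $R^Ct_0$ of $y_0$. So both anchors $y_1,y_2$ are within $R^Ct_0$ of $y_0$.

The slice through $c(I^\times,y_1)$ meets $\partial\cK$ in a convex curve. By Lemma \ref{compare} this curve is $O(\eta^{1/2})$-close to $\partial\cS_e$, and it surrounds a disk $|y|\le R^{-C}$ of interior classes. Follow it from $y_1$ to the ray through $y_2$. This arc stays within $R^Ct_0$ of $y_0$, so Lemma \ref{gap} applies at each of its points. If $\bar m\in\Z^2$ is primitive with direction close enough to that of $y_0$, then $m=\Pi^t\bar m$ is positive on the whole arc. Its endpoint is $R^C\eta^{1/2}$-close to $y_2$, hence flat. So it is a sliding arc, and the projection of a segment joins its endpoint to $c(I^\times,y_2)$ through free classes.

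At the last level $\bar\alpha$ varies by only $e_*$ on $\cS_e$, and $\cS_e$ contains the disk $|y|\le R^{-C}$. By convexity, the segment from the last anchor to $y=0$ consists of flat points. It leads to $c(I^\times,0)=[I^\times]$.
\end{proof}

\section{The infinite transition chains}
\begin{proof}[Proof of Theorem \ref{chain}]
Fix $\omega\in\Omega$ and $j\ge-1$. By Lemma \ref{regular}(1) there is a moderate $R_1$ such that the averaged system of $\Z k_j$ is $R_1$-regular along $\Theta_j$, except with probability $N^{-3}$. For these one-dimensional systems $\bar\alpha$ is constant on $|y|\le R_1^{-C}$. Choose $\ell_1\ll1/R_1$. All points $|y|\le\ell_1$ are then flat. Choose $\eta_1$ small enough to apply Lemma \ref{free} to them, and put $\zeta_1=\eta_1^{100}$.

Call a point of $\Theta_j$ a \emph{strong double resonance} if its frequency is orthogonal to some $l\notin\Z k_j$ with $|l|\le K/\zeta_1$. Both endpoints are of this kind. In the lattice \eqref{lattice} such vectors $l$ lie in a ball of radius $C/\zeta_1$. So there are at most $(N/\zeta_1)^C$ strong double resonances. The lattice of each has a basis $k_j,l'$ with $|l'|\le2K/\zeta_1$. By Lemma \ref{regular}(2) there is a moderate $R$, with $1/R\ll\eta_1$, such that all their averaged systems are $R$-regular, except with probability $N^{-3}$.

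Say that $(\omega,j)$ is \emph{good} if these regularity properties and \eqref{Z} hold. Suppose this is so. Around each strong double resonance remove from $\Theta_j$ the interval on which
$$|\la l',\partial h_K\ra|<2\zeta_1^{-2}K\sqrt a .$$
By Lemma \ref{path}(2) and (3), these intervals are disjoint and shorter than $a^{0.45}$, and \eqref{D} holds outside them for $\LL=\Z k_j$ and $\zeta=\zeta_1$, with a factor $2$ to spare.

By Lemma \ref{free}, for $I$ in the remaining part of $\Theta_j$ the classes $[I+y\sqrt a\,k_j/K]$, $|y|\le\ell_1$, are free. At each of them $\cK$ has a supporting hyperplane parallel to $k_j$. For fixed $I$ they form a convex plane curve, which is therefore a segment parallel to $k_j$.

An endpoint of a removed interval can be written as $I+\sqrt aK^{-1}\Pi^ty^*$, with $\Pi\,\partial h_K(I)=0$ and $Ay^*=(0,\pm2\zeta_1^{-2})+O(a^{1/4})$. Since $A_{22}\le C\zeta_1^{-2}$, we have $\la Ay^*,y^*\ra\ge\zeta_1^{-2}/C$. So $\max U+1\le\bar\alpha(y^*)\le R^2$, and Proposition \ref{cross} joins the projection of this endpoint to that of the double resonance.

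We have thus built a transition chain from $[I_K(\omega_{j-1})]$ to $[I_K(\omega_j)]$, within $a^{1/3}$ of $\Theta_j$. The points $I_K(\omega_j)$ and $I_{2K}(\omega_j)$ differ by $O(a^{3/4})$, by Lemma \ref{nf}. The segment between them consists of base points for the double resonance, at which $y=0$ is flat. So it projects to a path of free classes.

Suppose that $(\omega,j)$ is good for all $j$. Then these chains are consecutive. They start at the class $c_*=[I_1(\omega_{-2})]$, which does not depend on $\omega$, and by Lemma \ref{path}(1) they converge to the class of $\cT_\omega$.

At the scale $2^j$ one has $N\ge\log(1/\eps)+j$. So for each $\omega\in\Omega$, the probability that \eqref{xi} holds and some $(\omega,j)$ is not good is at most
$$C\sum_{j\ge0}(\log(1/\eps)+j)^{-3}=o(1),$$
uniformly in $\omega$. By Fubini's theorem and Markov's inequality, with probability $1-o(1)$ the vectors $\omega$ which are good for all $j$ fill the sphere up to measure $o(1)$. Choose a compact set $G$ of such vectors with the same property. By Lemma \ref{tori} we may take $\mathfrak T=\{\cT_\omega:\omega\in G\}$.
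\end{proof}

\section{Proof of Theorem \ref{main}}
Let $\cT\in\mathfrak T$ be the graph of $c+du$. The flow on its lift to $M$ is minimal, so $d_c(x,x')=u(x')-u(x)$. Hence every semi-static arc lies on $\cT$, that is, $\cR(c)=\cT$. By upper semi-continuity, $\cR(c')$ lies in any given neighborhood of $\cT$ when $c'$ is close to $c$.

A transition chain can be traversed in either direction. For (1), follow the chains of $\cT$ backwards to $c_*$, and then follow the chains of $\cT'$. Apply Proposition \ref{shadow} with $\varrho_i\to0$ as $|i|\to\infty$. The limit sets of the resulting orbit are contained in $\cT$ and $\cT'$, and they equal these tori by minimality.

For (2), take a sequence in $G$ in which each point of a countable dense subset occurs infinitely often. For its $i$-th term, follow the first $i$ chains from $c_*$ and return. Use constant chains for negative indices, and let $\varrho_i\to0$. The $\omega$-limit set of the orbit given by Proposition \ref{shadow} meets each torus of the dense subfamily, and so contains it. Being closed, it contains all tori of $\mathfrak T$. \qed

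\appendix
\section{The generic property of Ma\~n\'e sets}
Here $\eps$ is fixed, and constants may depend on it. Bumps are functions on $\T^n$, lifted to $M$. Those of radius $r$ are centered on a fixed grid of mesh $r^2$. Their Cameron--Martin norm for $\eps V$ is at most $r^{-C\log\log(1/r)}$.

\begin{lem}\label{many}
Let $r,\delta$ be small and $T\ge1$. Consider the event that there are $c\in\partial\cK$, bumps $\phi_1,\dots,\phi_p$ of radius $r$ with disjoint supports, and curves $\gamma_1,\dots,\gamma_p$ in $M$ of duration at most $T$, such that $\int_{\gamma_i}\phi_i\,dt\ge r/C$, $\gamma_i$ misses the other supports, and one of the following holds:
\begin{enumerate}
\item[(a)] the curves are closed and $A_c(\gamma_i)\le\delta$;
\item[(b)] they have common endpoints $x,x'$ and $A_c(\gamma_i)\le d_c(x,x')+\delta$.
\end{enumerate}
Its probability is at most $(CT/\delta)^{3n+1}\big(\delta\,r^{-C\log\log(1/r)}\big)^p$.
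\end{lem}
\begin{proof}
Split the event according to the bumps, the value of $c$ up to $\delta/T$ and, in case (b), the values of $x,x',d_c(x,x')$ up to $\delta$. Suppose that $\eps V$ and $\eps V+\sum b_i\phi_i$ fall in the same case. With its parametrization kept fixed, the action of $\gamma_i$ changes by $-b_i\int_{\gamma_i}\phi_i\,dt+O(\delta)$. The new action is at least $0$ in case (a), and at least $d_c(x,x')-C\delta$ in case (b). So $b_i\le C\delta/r$, and by symmetry $|b_i|\le C\delta/r$. Now apply \eqref{gauss}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
Apply case (a) with a sufficiently large constant $p=p_0(n)$. The Borel--Cantelli lemma gives the following, almost surely.

$(**)$ \emph{For large $i$, with $s=2^{-i}$ and $t=2^{-i^2}$, no $c\in\partial\cK$ has $p_0$ closed curves with duration in $[1,t^{-n-1}]$ and action at most $t$ whose projections to $\T^n$ are $10s$-separated.}

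By the pigeonhole principle, every semi-static arc of duration $Ct^{-n}$ contains an arc which a segment of length $t/C$ closes up to such a curve. Static classes are compact and invariant, and their projections to $\T^n$ are equal or disjoint. So there are fewer than $2^np_0$ of them.

Suppose that a compact set $Y\subset\cN(c)\setminus\cA(c)$ has positive two-dimensional measure. Let $r=2^{-i}$, $s=2^{-i^2}$ and $t=2^{-i^4}$, with $i$ large. Then $Y$ contains $r^{-2}/C_Y$ points whose projections to $\T^n$ are $30r$-separated. Choose a semi-static curve through each. There is a subsolution which is strict off $\cA(c)$ \cite{FS}, so these curves spend a bounded total time outside any fixed neighborhood of $\cA(c)$. Hence, in $\T^n$, each of them passes within $10r$ of at most $C_Y/r$ of the points. We can therefore select $r^{-1/2}$ points such that the curve $\gamma_k$ through one of them misses the $10r$-balls about the others. Put a bump of radius $r$ at each selected point.

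The curve $\gamma_k$ visits its own ball during boundedly many unit time intervals. So, within time $t^{-n-1}$ before and after the selected point, it has arcs of duration $Ct^{-n}$ which miss all the balls. They give two closed curves as in $(**)$, through points $x_k^-$ and $x_k^+$ of $\gamma_k$.

Let $D(x,x')$ be the infimum of $A_c+t^{n+2}\cdot\text{duration}$ over the curves from $x$ to $x'$ which miss the supports of the bumps. Then $D\ge d_c$, and almost optimal curves have duration at most $Ct^{-n-2}$. The function $\bar D(x,x')=D(x,x')+D(x',x)$ is a pseudo-distance, invariant under the deck group of $M$. Each of our closed curves has $\bar D$-diameter at most $2t$, and $\bar D(x,x')\le C|x-x'|$ for nearby points on these curves.

By $(**)$, a $3\sqrt s$-separated subset of $\{x_k^\pm\}$ for $\bar D$ has fewer than $2^np_0$ elements. So there are $x^-,x^+$ such that $\bar D(x^\pm,x_k^\pm)\le3\sqrt s$ for at least $r^{-1/3}$ indices $k$. For each such $k$, join $x^-$ to $x_k^-$ and $x_k^+$ to $x^+$ by curves almost optimal for $D$, and follow $\gamma_k$ in between. Since $\gamma_k$ is semi-static, the triangle inequality shows that the resulting curve has action at most $d_c(x^-,x^+)+7\sqrt s$.

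This is case (b) of Lemma \ref{many}, with $p=\lfloor r^{-1/3}\rfloor$, $\delta=7\sqrt s$ and $T=t^{-n-3}$. Its probability is at most $2^{Ci^4-p}$, which is summable in $i$. So almost surely no such $c$ and $Y$ exist.
\end{proof}

\section{Connecting orbits}
We prove Proposition \ref{shadow}, following the ideas of \cite{M93,Be,LC}. After subdivision, each path of a chain has a vector $m$ which is positive along all of it. The vector $m$ changes only at free classes.

Fix such a path. For some $\ell>0$ the classes $c-\ell m$, with $c$ on the path, have smooth strict subsolutions depending continuously on $c$. Let $\mu$ be a form on $M_m$ which on each slab $|\tau-j|\le2$ is close enough to some class of the path. Patching these subsolutions by a partition of unity in $\tau$ gives
\begin{equation}\label{coercive}
A_\mu(\gamma)\ge C^{-1}\mathrm{length}(\gamma)-2\ell\,\Delta\tau-C,
\end{equation}
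where $C$ now depends on the path. So minimizers exist, and a curve between two levels of $\tau$ which is within $1$ of minimizing stays within a fixed distance $C_0$ of the slab between them. Also, long curves of bounded action have large $\Delta\tau$.

Write $x+j$ for the deck translates in $M_m$. A \emph{leg} of class $c$ from $x$ to $x'$ is a curve from $x$ to one of the points $x'+j$, $n_1\le j\le n_2$. By \eqref{coercive}, for every $\kappa>0$ there are arbitrarily large $n_1\le n_2$ such that the least action of a leg is within $\kappa$ of $B_c(x,x')$, uniformly on compact sets.

As $\kappa\to0$ and $n_1\to\infty$, all points of optimal legs approach $\cR(c)$. Indeed, consider an arc of bounded length of such a leg, from $z'$ to $z$, which is preceded by a long part of the leg. That part has action at least $B_c(x,z')-o(1)$, and
$$B_c(x,x')\le B_c(x,z')+d_c(z',z)+d_c(z,x').$$
So the arc has action at most $d_c(z',z)+o(1)$. The same holds if it is followed by a long part.

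\begin{lem}\label{small}
Let $m$ be positive for $c^*$, and let $J>0$. Let $c,c'\in\partial\cK$ and a form $\mu$ on $M_m$ be within $\kappa$ of $c^*$. Let $u^-$ be a backward solution for $c$ and $u^+$ a forward solution for $c'$. Consider the curves from $\{\tau=0\}$ to $\{\tau=J\}$ which come within $\kappa$ of minimizing
$$u^-(\mathrm{start})+A_\mu-u^+(\mathrm{end}).$$
As $\kappa\to0$, they are uniformly close to arcs of bi-infinite semi-static curves of $c^*$.
\end{lem}
\begin{proof}
By compactness it is enough to treat $\kappa=0$. The functional is at least $(u^--u^+)(\mathrm{end})$. A minimum point of $u^--u^+$ on $M$ lies on a bi-infinite curve calibrated by both functions, and this curve crosses all levels of $\tau$. So the minimum of the functional is $\min(u^--u^+)$. Every minimizer is therefore calibrated by $u^-$ and ends at a minimum point of $u^--u^+$. It extends to a bi-infinite calibrated curve.
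\end{proof}

A \emph{block} from $(c,m)$ to $(c',m')$ is an action $\mathbb A$ on curves, possibly broken, from a level of $\tau$ in $M_m$ to a level in $M_{m'}$, with the following two properties. First, within distance $C_0$ of these levels $\mathbb A$ is given by the forms $c$ and $c'$. Second, for some $\kappa>0$ and all $u^\mp$ as above, every curve which minimizes $\mathbb A$ between its endpoints and comes within $\kappa$ of minimizing $u^-(\mathrm{start})+\mathbb A-u^+(\mathrm{end})$ is an orbit of energy $E$.

Let $c,c'$ be points of a sliding arc near a given point $c^*$ of it. There is a form $\mu$ close to $c^*$ which is closed near the lift of $\cN(c^*)$ and interpolates between $c$ and $c'$. By Lemma \ref{small} it defines a block from $(c,m)$ to $(c',m)$.

\begin{lem}\label{gate}
Let $c^*$ be free and let $m,m'$ be positive for $c^*$. Given a neighborhood of $\cR(c^*)$, for all $c,c'\in\partial\cK$ close enough to $c^*$ there is a block from $(c,m)$ to $(c',m')$ whose orbits stay in this neighborhood.
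\end{lem}
\begin{proof}
Write $B=B_{c^*}$, and choose a point $z_i$ in each static class. A point $x_0\in\cN(c^*)\setminus\cA(c^*)$ lies on an orbit from one class to another, say from that of $z_1$ to that of $z_2$. It minimizes $b=B(z_1,\cdot)+B(\cdot,z_2)$. The minimum set of $b$ lies in $\cN(c^*)$ and carries a continuous field of calibrated velocities.

By Proposition \ref{generic}, a Lipschitz map to $\R^2$ sends $\cN(c^*)\setminus\cA(c^*)$ to a null set. So there is a small $(n-1)$-dimensional disk $\Sigma$, crossed by the orbit of $x_0$ and transverse to that field, whose boundary misses $\cN(c^*)$. Thus $\min_{\partial\Sigma}b>\min_\Sigma b$.

For the same reason we can find a function $\chi$ on $M$ and a smooth step function $\psi(\tau)$, increasing from $0$ to $1$, with the following properties. The function $\chi$ equals $1$ near the class of $z_1$ and $0$ near the other classes, and $d\chi\wedge d\psi$ vanishes near the lift of $\cN(c^*)$. For small $\beta>0$ put $\mu=c^*+\beta\chi\,d\psi$ on a slab containing the support of $d\psi$ with a margin $C_0$. Let $\mathsf m_{ij}$ be the minimum of $B(z_i,\mathrm{start})+A_\mu+B(\mathrm{end},z_j)$ across the slab. Then $\mathsf m_{ij}=B(z_i,z_j)+O(\beta)$. For $i=j$ the minimizers are near the class of $z_i$. Hence $\mathsf m_{11}=-\beta$, and $\mathsf m_{ii}=0$ for $i\ne1$.

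A simple cycle through at least two classes has positive total weight when $\beta$ is small. So an optimal sequence of $J$ transitions changes class boundedly often, and for large $J$ it visits the class $1$. Now place $J$ copies of the slab in a row, each followed by a leg of class $c^*$, and start with any backward solution $u^-=\min_i(u^-(z_i)+B(z_i,\cdot))$. If the legs are accurate enough, the triangle inequality shows that the least action up to a point $x$ is
$$u^-(z_1)-J\beta+B(z_1,x)+O(\beta),$$
uniformly in $J$ and $u^-$. Make the time-reversed construction in $M_{m'}$ with the class of $z_2$, and join the two halves at a variable point $x\in\Sigma$.

The total least action is then $b(x)+O(\beta)$, up to a constant. For small $\beta$ an optimal $x$ is therefore interior to $\Sigma$, and the two arcs adjacent to it are close to a calibrated orbit crossing $\Sigma$ transversally. By Lemma \ref{small}, optimal curves miss the supports of the forms $d\mu$.

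All lengths are now bounded. Replace $c^*$ by $c$ in the first half and by $c'$ in the second, and add $\la c-c',x-x_0\ra$ to the action. By compactness the properties just stated persist for almost minimizers, when $c,c'$ are close to $c^*$. A curve which minimizes between its endpoints is then an orbit on each side of $x$. Varying $x$ shows that its two momenta agree on $T_x\Sigma$. They have the same energy and are close to a momentum whose velocity is transverse to $\Sigma$, so they coincide. The assertion on $\cR(c^*)$ follows from Lemma \ref{small} and the property of legs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shadow}]
By compactness, each chain $\Gamma_i$ gives a finite sequence of consecutive blocks, whose orbits are as close as we wish to $\bigcup_{c\in\Gamma_i}\cR(c)$. Insert a leg between each two blocks. Take its error smaller than a tenth of the numbers $\kappa$ of both neighbors, and take it so accurate and so long that it satisfies the required localization.

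Minimize the total action over a finite part of this bi-infinite sequence, with fixed endpoints, with respect to the curve and to the integers in the legs. By \eqref{coercive}, each portion of the minimizer feels only the form of its own block or leg. Its portion in a block comes within $\kappa$ of the minimum for $u^-=B_c(x,\cdot)$ and $u^+=-B_{c'}(\cdot,x')$, where $x,x'$ are the far ends of the adjacent legs. So this portion is an orbit. Along the legs and at their ends the form is closed and there is no constraint, so the whole minimizer is an orbit of energy $E$.

The time spent in each block or leg is bounded independently of the finite part chosen. A limit of these orbits has the required properties.
\end{proof}

\end{document}
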